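# Strong Gaussian approximation of aggregated random fields, and a Komlós–Major–Tusnády theorem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple a sum of independent bounded random fields with the Gaussian field having the same mean and covariance. Up to logarithmic factors, the best uniform error in the worst case is a factorization norm of the set of possible summands. It follows that partial sums of an i.i.d. field on $\mathbb Z^d$ with exponential moments, and the empirical process of any distribution on $\mathbb R^d$, admit Gaussian approximations with polylogarithmic error for every $d$. For $d\ge3$, the earlier error bounds known to us are polynomial. For the uniform empirical process, the optimal power of the logarithm lies between $d-1$ and $d+1$. We also obtain the optimal polynomial rate for classes of Vapnik–Chervonenkis type, and pathwise approximations for long-range dependent fields built by aggregation or by filtering.

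## 1. Introduction and main results

The Brownian sheet, fractional Brownian sheets and their operator-scaling relatives serve as large-scale descriptions of discrete random fields. The description is usually justified by a functional central limit theorem. For instance, Shen and Wang [25] add up independent copies of a $\pm1$-valued planar field. They show that the sums over rectangles converge to an operator-scaling Gaussian field when the number of copies grows fast enough with the rectangle.

A weak limit theorem does not say how close the discrete model is to a Gaussian one. For that, one constructs both on one probability space and estimates their uniform distance. With one time parameter, this problem was solved in the 1970s. With three or more parameters it has remained open, to our knowledge, even for independent signs.

In this paper we solve it up to powers of the logarithm. Aggregation is the natural setting, because partial-sum fields and empirical processes are both sums of independent random fields. We first recall what is known, and then describe the model and the results.

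### 1.1. The Hungarian construction

Komlós, Major and Tusnády [13] proved that a centered random walk whose steps have an exponential moment can be kept within $O(\log n)$ of a Brownian motion for $n$ steps. They proved the same bound for the distance between the unnormalized empirical process $n(F_n-F)$ on the line and $\sqrt n$ times a Brownian bridge. Tusnády [29] obtained $O(\log^2n)$ for the uniform distribution on the square. His question on the combinatorial discrepancy of boxes arose from the attempt to go further; see [19].

For $d\ge3$, the best bounds known to us are powers of $n$. Up to logarithms, the error for the uniform empirical process was bounded by $n^{1/2-1/(2d+2)}$ in [9], by $n^{1/2-1/(2d)}$ in [18, 23], and by $n^{5/12}$ in [24]. See [8] for recent work in this direction. For i.i.d. fields on a cube of side $N$, Rio [22] obtained $N^{(d-1)/2}$ up to logarithms.

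Most of these results also cover Euclidean balls, for which Beck [3] showed that a polynomial error is unavoidable. For boxes, his lower bound is only $(\log n)^{(d-1)/2}$.

### 1.2. A general aggregated model

We regard a random field on a set of $T$ points as a random vector in $\mathbb R^T$. Let $\mathcal K\subset\mathbb R^T$ be bounded, and let $X^1,\dots,X^n$ be independent fields with values in $\mathcal K$. They need not have the same law. Set
$$S=X^1+\dots+X^n,$$
and let $G$ be a Gaussian field with the mean and covariance of $S$.

For $x_1,\dots,x_m\in\mathbb R^T$, let $\gamma(x_1,\dots,x_m)$ be the least $D$ for which there are vectors $a_i,v_f$ in a Euclidean space with
$$x_i(f)=\langle v_f,a_i\rangle,\qquad |a_i|\le1,\qquad |v_f|\le D\qquad(i\le m,\ f\le T).\tag{1.1}$$
This is the $\gamma_2$ norm of the matrix with columns $x_i$. Projecting onto the span of the $v_f$, we may take the space to have dimension at most $T$. Put
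$$\gamma_{\mathcal K}(m)=\sup_{x_1,\dots,x_m\in\mathcal K}\gamma(x_1,\dots,x_m).$$
This function is nondecreasing, and $\gamma_{\mathcal K}(1)=\sup_{x\in\mathcal K}\|x\|_\infty$. Taking the direct sum of two factorizations gives
$$\gamma_{\mathcal K}(2m)\le\sqrt2\,\gamma_{\mathcal K}(m).\tag{1.2}$$

The basic example is the matrix $\mathbf 1_{\{\boldsymbol j\le\boldsymbol t\}}$, with $\boldsymbol j,\boldsymbol t\in\{1,\dots,N\}^d$. Let $\ell=\lfloor\log_2N\rfloor+1$. Every initial interval of $\{1,\dots,N\}$ is a disjoint union of at most $\ell$ dyadic intervals, and every point lies in $\ell$ dyadic intervals of length at most $N$. Taking tensor products, we get
$$\gamma\big((\mathbf 1_{\{\boldsymbol j\le\,\cdot\,\}})_{\boldsymbol j}\big)\le(\log_2N+1)^d.\tag{1.3}$$

### 1.3. Main results

The letters $c$ and $C$ denote positive constants that may change from line to line. In Theorems 1.1 and 1.2 and their proofs, they are absolute unless marked otherwise.

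**Theorem 1.1.** *Let $p\ge\log(8nT)$.*

*(i) Suppose that $\gamma_{\mathcal K}(m)\le D(m/n)^\kappa$ for all $m\ge n$, where $0\le\kappa<1/2$. Then there is a coupling such that*
$$\mathbb P\big(\|S-G\|_\infty>C_\kappa Dp\big)\le e^{-p}.$$

*(ii) Without that assumption, the same holds with $C\gamma_{\mathcal K}(n)\,p^2$ in place of $C_\kappa Dp$.*

The case $\kappa=0$ is a dimension-free coupling in Hilbert space. Let $X^1,\dots,X^n$ be independent vectors of norm at most one, and let $v_1,\dots,v_T$ be any unit vectors. Then one can arrange that
$$\mathbb P\Big(\max_{f\le T}|\langle v_f,S-G\rangle|>Cp\Big)\le e^{-p},\qquad p\ge\log(8nT).\tag{1.4}$$
No condition is placed on the covariance.

The next result shows that $\gamma_{\mathcal K}(n)$ is the right parameter.

**Theorem 1.2.** *Suppose that $0\in\mathcal K=-\mathcal K\ne\{0\}$. There are i.i.d. fields $X^1,\dots,X^n$ with values in $\mathcal K$ such that, under every coupling,*
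$$\mathbb P\big(\|S-G\|_\infty>c\,\gamma_{\mathcal K}(n)/\log(2n)\big)\ge1/2.$$

We turn to the classical problems of Section 1.1.

**Theorem 1.3.** *Let $(\xi_{\boldsymbol j})_{\boldsymbol j\in\mathbb Z^d}$ be i.i.d. with mean $0$ and variance $1$. The field can be coupled with i.i.d. standard normal variables $(g_{\boldsymbol j})$ so that, almost surely,*
$$\max_{R\subset[-N,N]^d}\Big|\sum_{\boldsymbol j\in R}(\xi_{\boldsymbol j}-g_{\boldsymbol j})\Big|=\begin{cases}O(\log^{d+1}N)&\text{if }\xi_{\boldsymbol 0}\text{ is bounded},\\ O(\log^{d+2}N)&\text{if }\mathbb Ee^{\lambda|\xi_{\boldsymbol 0}|}<\infty\text{ for some }\lambda>0,\\ O(N^{d/r}\log^{d+1}N)&\text{if }\mathbb E|\xi_{\boldsymbol 0}|^r<\infty,\ r>2.\end{cases}$$
*The maximum is over all axis-parallel boxes $R$.*

The $g_{\boldsymbol j}$ can be taken to be the increments of a Brownian sheet over unit cubes.

Next, let $F_n$ be the empirical distribution function of $n$ independent samples from a distribution function $F$ on $\mathbb R^d$. An $F$-bridge $B$ is a centered Gaussian field with covariance $F(\boldsymbol x\wedge\boldsymbol y)-F(\boldsymbol x)F(\boldsymbol y)$. An $F$-Kiefer process $K(\cdot,n)$ is the partial-sum process of independent $F$-bridges.

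**Theorem 1.4.** *Let $F$ be any distribution function on $\mathbb R^d$.*

*(i) For $A>0$ and $n\ge2$, there is a coupling such that*
$$\mathbb P\big(\|n(F_n-F)-\sqrt n\,B\|_\infty>C_{d,A}\log^{d+1}n\big)\le n^{-A}.$$

*(ii) There is a coupling such that $\|n(F_n-F)-K(\cdot,n)\|_\infty=O(\log^{d+2}n)$ almost surely.*

*(iii) If $F$ is uniform on $[0,1]^d$ and $d\ge2$, then, uniformly over all couplings,*
$$\mathbb P\big(\|n(F_n-F)-\sqrt n\,B\|_\infty\le c_d\log^{d-1}n\big)\to0.$$

For more general index sets, let $\mathcal F$ be a countable class of measurable functions bounded by $1$. Assume that for some $V>1$ and $K_0\ge1$, its covering numbers satisfy
$$N(\mathcal F,L^2(Q),\delta)\le K_0\delta^{-2V},\qquad 0<\delta\le1,\tag{1.5}$$
for every probability measure $Q$. This holds for classes of sets of Vapnik–Chervonenkis dimension $V$ [12]. Let $G_P$ be the centered Gaussian process on $\mathcal F$ with covariance $P(fg)-Pf\,Pg$.

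**Theorem 1.5.** *Let $U_1,\dots,U_n$ be i.i.d. with any law $P$, where $n\ge2$, and let $A>0$. Under (1.5), there is a coupling such that*
$$\mathbb P\Big(\sup_{f\in\mathcal F}\Big|\frac1{\sqrt n}\sum_{i=1}^n\big(f(U_i)-Pf\big)-G_P(f)\Big|>C_{V,K_0,A}\,n^{-1/(2V)}\log n\Big)\le n^{-A}.$$

Finally, we treat the two standard constructions of long-range dependence. Write $\psi_\delta(j)$ for the coefficient of $z^j$ in $(1-z)^{-\delta}$, with $\psi_\delta(j)=0$ for $j<0$.

**Corollary 1.6.** *(i) Let $X^1,\dots,X^n$ be independent copies of any centered $[-1,1]$-valued field on a lattice box $\Lambda$. Let $\mathfrak X$ be a centered Gaussian field with the covariance of $X^1$. For $p\ge\log(8n|\Lambda|)$, there is a coupling such that*
$$\mathbb P\Big(\max_{\boldsymbol t\in\Lambda}\Big|\sum_{\boldsymbol j\in\Lambda,\ \boldsymbol j\le\boldsymbol t}\Big(\sum_{i=1}^nX^i_{\boldsymbol j}-\sqrt n\,\mathfrak X_{\boldsymbol j}\Big)\Big|>C|\Lambda|p\Big)\le e^{-p}.$$

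*(ii) Let $\boldsymbol H\in(0,1)^d$, let $\xi$ be as in Theorem 1.3 and bounded, and set*
$$Z_{\boldsymbol j}=\sum_{\boldsymbol s\in\mathbb Z^d}\prod_{k=1}^d\psi_{H_k-1/2}(j_k-s_k)\,\xi_{\boldsymbol s}.$$
*Define $Z'$ in the same way from the coupled field $g$. Almost surely,*
$$\max_{\boldsymbol t\in\{1,\dots,N\}^d}\Big|\sum_{\boldsymbol 1\le\boldsymbol j\le\boldsymbol t}(Z_{\boldsymbol j}-Z'_{\boldsymbol j})\Big|=O\big(N^{\sum_k(H_k-1/2)_+}\log^{d+1}N\big).$$

### 1.4. Discussions

**Remark 1.7.** Each of the three main theorems of [25] divides the aggregated sum by $a\sqrt n$, with $a$ depending on $\Lambda$. Each assumes that $\rho=|\Lambda|^2/(a^2n)$ tends to zero. By Corollary 1.6(i), the normalized field is within $Cp\sqrt\rho$ of the Gaussian field obtained by first sending the number of copies to infinity. This compares the single and double limits of [25] path by path, and it uses nothing about the dependence inside one copy. In part (ii), the partial sums themselves are of order $N^{\sum_kH_k}$.

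**Remark 1.8.** The logarithm in (1.4) is necessary. Let each of $T$ independent coordinates be a sum of $r=\lfloor\frac14\log T\rfloor$ signs. Then $\|S\|_\infty\le r$, while $\|G\|_\infty\ge2r$ with probability tending to one.

We do not determine the exact power of the logarithm in Theorems 1.3 and 1.4. In the cases covered by [13, 29], the classical bounds are sharper than ours.

**Remark 1.9.** The $\gamma_2$ norm agrees with hereditary discrepancy up to logarithmic factors [20]; one direction rests on Banaszczyk's theorem [2]. Theorems 1.1 and 1.2 thus identify the worst-case error of Gaussian approximation with hereditary discrepancy, up to such factors. This explains why boxes and balls behave differently.

It also shows that the power of $n$ in Theorem 1.5 cannot be improved for integer $V$. Half-spaces $H\subset\mathbb R^d$ satisfy (1.5) with $V=d$ and have discrepancy of order $n^{1/2-1/(2d)}$ [1, 19]. Now apply Theorem 1.2 to the functions $(x,\eta)\mapsto\eta\mathbf 1_H(x)$, $\eta\in\{0,\pm1\}$. For comparison, under (1.5) alone Berthet and Mason [4] obtained the rate $n^{-1/(2+10V)}$, up to logarithms.

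**Remark 1.10.** Our proof does not use conditional quantile transforms. It integrates a score function along a Gaussian smoothing, an idea from [21, 15]. Bonis [7] handled discrete laws by adding terms of zero conditional expectation to the score, and we do the same. The multivariate bounds in [7, 10, 30] depend polynomially on the dimension. We choose the added terms so that, apart from a negligible remainder, the score comes from a Rademacher sum *given the smoothing noise*. It can then be estimated in each direction separately.

A second ingredient compares Gaussian fields with random and deterministic covariances. A halving argument, modeled on the transference principle of discrepancy theory [17, 19], joins the two.

Section 2 proves Theorem 1.1 and Section 3 proves Theorem 1.2. Lattice fields are treated in Section 4 and empirical processes in Section 5. Once a measurable function of a random element has been coupled, we extend the coupling to the element itself by conditional sampling, without further comment.

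## 2. Proof of Theorem 1.1

Write $\mathcal L(\xi)$ for the law of $\xi$, and $\mathcal N(\Sigma)$ for the centered Gaussian law with covariance $\Sigma$. For laws $\mu,\nu$ on $\mathbb R^T$, let $\pi_r(\mu,\nu)$ be the infimum of $\mathbb P(\|\xi-\eta\|_\infty>r)$ over all their couplings $(\xi,\eta)$.

By Strassen's theorem [26], the infimum is attained and equals $\sup_E(\mu(E)-\nu(E^r))$. Here $E$ ranges over closed sets and $E^r$ is the closed $r$-neighborhood of $E$. Consequently,
$$\begin{gathered}\pi_{r+r'}(\mu,\lambda)\le\pi_r(\mu,\nu)+\pi_{r'}(\nu,\lambda),\qquad \pi_r(\mu*\lambda,\nu*\lambda)\le\pi_r(\mu,\nu),\\ \pi_r(\mathbb E\mu,\mathbb E\nu)\le\mathbb E\,\pi_r(\mu,\nu)\quad\text{for random laws }\mu,\nu.\end{gathered}\tag{2.1}$$
If $Z$ is a centered Gaussian vector in $\mathbb R^T$ whose coordinates have variance at most $\sigma^2$, then
$$\mathbb P\big(\|Z\|_\infty>\sigma\sqrt{6p}\big)\le2Te^{-3p}.\tag{2.2}$$
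Throughout, the $\varepsilon_i$ are independent symmetric signs. Note that $p\ge\log(8nT)$ implies $p\ge2$.

The first estimate treats Rademacher sums.

**Proposition 2.1.** *If $\gamma(x_1,\dots,x_n)\le D$ and $p\ge\log(8nT)$, then*
$$\pi_{CDp}\Big(\mathcal L\Big(\sum_i\varepsilon_ix_i\Big),\ \mathcal N\Big(\sum_ix_ix_i^\top\Big)\Big)\le e^{-p}.$$

By scaling, assume $D=1$, and take $a_i,v_f\in\mathbb R^M$ as in (1.1). Let $A$ have columns $a_i$ and let $\mathsf V$ have rows $v_f$. Let $W,W'$ be independent standard Gaussian vectors in $\mathbb R^M$, independent of $\varepsilon$. For $t>0$, put
$$Y_t=A\varepsilon+\sqrt t\,W,\qquad\Sigma_t=AA^\top+tI,\qquad\theta_i=\frac{\langle a_i,W+\mathrm iW'\rangle}{\sqrt t}.$$
Let $\varrho_t$ be the density of $Y_t$.

**Lemma 2.2.** *Let $B$ be any polynomial, and set $Q(z)=1-B(z)\cosh z$ and $R(z)=B(z)\sinh z-z$. Then*
$$Y_t+\Sigma_t\nabla\log\varrho_t(Y_t)=\sum_{i=1}^na_i\,\mathbb E\big[\varepsilon_iQ(\theta_i)+R(\theta_i)\,\big|\,Y_t\big].\tag{2.3}$$

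*Proof.* Differentiating the Gaussian mixture gives $\nabla\log\varrho_t(Y_t)=-t^{-1/2}\mathbb E[W\mid Y_t]$. Hence the left side of (2.3) equals
$$\mathbb E\big[A\varepsilon-t^{-1/2}AA^\top W\,\big|\,Y_t\big]=\sum_ia_i\,\mathbb E[\varepsilon_i-\theta_i\mid Y_t].$$
Since $e^{-\varepsilon_i\theta_i}=\cosh\theta_i-\varepsilon_i\sinh\theta_i$, we have
$$\varepsilon_i-\theta_i=\varepsilon_iQ(\theta_i)+R(\theta_i)+\varepsilon_ie^{-\varepsilon_i\theta_i}B(\theta_i).$$
It remains to show that the last term has conditional expectation zero.

Let $\Phi$ be an entire function of exponential type, and let $w\in\mathbb R^M$. The law of $\theta_i$ is invariant under rotations of $\mathbb C$. A shift of $W$, followed by the mean value property, therefore gives
$$\mathbb E\big[\Phi(\theta_i)e^{\sqrt t\langle w,W\rangle}\big]=e^{t|w|^2/2}\,\mathbb E\,\Phi(\langle w,a_i\rangle+\theta_i)=e^{t|w|^2/2}\,\Phi(\langle w,a_i\rangle).$$
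Apply this conditionally on $\varepsilon$, with $\Phi(z)=e^{-\varepsilon_iz}B(z)$. We obtain
$$\mathbb E\big[\varepsilon_ie^{-\varepsilon_i\theta_i}B(\theta_i)\,e^{\langle w,Y_t\rangle}\big]=e^{t|w|^2/2}B(\langle w,a_i\rangle)\,\mathbb E\Big[\varepsilon_i\exp\sum_{j\ne i}\varepsilon_j\langle w,a_j\rangle\Big]=0.$$
This holds for all $w$, so uniqueness of Laplace transforms completes the proof. ∎

The choice $B(z)=z/\sinh z$ would make $R$ vanish. That function has poles, so we use a Taylor polynomial instead.

*Proof of Proposition 2.1.* Let $B$ be the Taylor polynomial of $z/\sinh z$ of order $\lceil3p\rceil$. By Cauchy's estimate on $|z|=3$, the $j$-th Taylor coefficient is at most $C3^{-j}$ in modulus. Since $1-z\coth z=O(z^2)$ and $\lceil3p\rceil+1\le4p$, it follows that
$$\begin{aligned}&|Q(z)|\le C|z|^2,\quad|R(z)|\le Ce^{-3p}|z|^2&&\text{for }|z|\le1,\\&|Q(z)|+|R(z)|\le Ce^{4p|z|^2}&&\text{for }|z|>1.\end{aligned}$$

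Set $s=32p$ and let $t\ge s$. The variable $|\theta_i|^2$ is exponential with mean at most $2/t$. Thus $\||\theta_i|^2\|_{L^p}\le2p/t$, and
$$\mathbb E\big[e^{4p|\theta_i|^2};\,|\theta_i|>1\big]\le e^{-t/8}\,\mathbb Ee^{t|\theta_i|^2/4}\le2e^{-t/8}\le Ce^{-3p}/t.$$
Write $\varepsilon_iQ(\theta_i)+R(\theta_i)=\varepsilon_iQ_i+\zeta_i$, where $Q_i=Q(\theta_i)\mathbf 1_{\{|\theta_i|\le1\}}$. Then
$$\|Q_i\|_{L^p}\le Cp/t,\qquad\mathbb E|\zeta_i|\le Ce^{-3p}/t.$$
The vector $(Q_i)$ is independent of $\varepsilon$. For $u\in\mathbb R^n$, apply Khintchine's inequality given $(W,W')$, and then Minkowski's inequality in $L^{p/2}$. This gives the first of the bounds
$$\Big\|\sum_iu_i\varepsilon_iQ_i\Big\|_{L^p}\le\frac{Cp^{3/2}|u|}t,\qquad\mathbb E\Big|\sum_iu_i\zeta_i\Big|\le\frac{C\sqrt n\,e^{-3p}|u|}t.\tag{2.4}$$
The second follows from $\sum_i|u_i|\le\sqrt n|u|$.

We now construct the coupling. The heat equation $\partial_t\varrho_t=\frac12\Delta\varrho_t$ is the continuity equation for the velocity field $-\frac12\nabla\log\varrho_t$. This field is smooth. It is also Lipschitz in space, uniformly for $t\ge s$, because
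$$\nabla^2\log\varrho_t(y)=-t^{-1}I+t^{-2}\operatorname{Cov}(A\varepsilon\mid Y_t=y)$$
and $A\varepsilon$ is bounded. Hence the solution of
$$\frac d{dt}\widetilde Y_t=-\tfrac12\nabla\log\varrho_t(\widetilde Y_t),\qquad\widetilde Y_s=Y_s,$$
has density $\varrho_t$ for every $t\ge s$.

Put $U_t=\Sigma_s^{1/2}\Sigma_t^{-1/2}\widetilde Y_t$. Then $U_s=Y_s$, and $U_t$ converges in law to $\mathcal N(\Sigma_s)$ as $t\to\infty$. Moreover,
$$\frac d{dt}U_t=-\tfrac12\Sigma_s^{1/2}\Sigma_t^{-3/2}\big(\widetilde Y_t+\Sigma_t\nabla\log\varrho_t(\widetilde Y_t)\big).$$

Fix $f$, and set $u=A^\top\Sigma_t^{-3/2}\Sigma_s^{1/2}v_f$. The matrices $AA^\top$ and $\Sigma_s$ commute with $\Sigma_t$ and are dominated by it, so $|u|\le t^{-1/2}$. By Lemma 2.2, (2.4) and the conditional Jensen inequality,
$$\Big|\frac d{dt}\langle v_f,U_t\rangle\Big|\le\alpha_t+\beta_t,\qquad\|\alpha_t\|_{L^p}\le Cp^{3/2}t^{-3/2},\qquad\mathbb E\beta_t\le C\sqrt n\,e^{-3p}t^{-3/2}.$$
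Here $\alpha_t$ and $\beta_t$ are the moduli of the conditional expectations of the two sums in (2.4) given $Y_t=y$, evaluated at $y=\widetilde Y_t$. Integrating in $t$ gives
$$\Big\|\int_s^\infty\alpha_t\,dt\Big\|_{L^p}\le Cp,\qquad\mathbb E\int_s^\infty\beta_t\,dt\le C\sqrt n\,e^{-3p}.$$
In particular, $\mathsf VU_t$ converges almost surely, and its limit has law $\mathcal N(\mathsf V\Sigma_s\mathsf V^\top)$. Markov's inequality and a union bound over $f$ yield
$$\pi_{Cp}\big(\mathcal L(\mathsf VY_s),\ \mathcal N(\mathsf V\Sigma_s\mathsf V^\top)\big)\le T(1+\sqrt n)e^{-3p}.$$

These two laws are the laws in the proposition, each convolved with $\mathcal L(\sqrt s\,\mathsf VW)$. By (2.2), removing each convolution costs $Cp$ in distance and $2Te^{-3p}$ in probability. The total probability is at most $6nTe^{-3p}\le e^{-p}$. ∎

The second estimate compares two Gaussian laws. One uses a random member of each pair of vectors, and the other uses both members with half the weight.

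**Proposition 2.3.** *Suppose that $\gamma(x_1,\dots,x_n,y_1,\dots,y_n)\le D$ and $p\ge\log(8nT)$. Put*
$$\Sigma=\frac12\sum_i(x_ix_i^\top+y_iy_i^\top),\qquad\Delta=\frac12\sum_i\varepsilon_i(x_ix_i^\top-y_iy_i^\top).$$
*Then $\mathbb E\,\pi_{CDp}\big(\mathcal N(\Sigma+\Delta),\mathcal N(\Sigma)\big)\le e^{-p}$.*

We use two standard inequalities. For symmetric $M\times M$ matrices $B_i$, the operator norm satisfies [28]
$$\mathbb P\Big(\Big\|\sum_i\varepsilon_iB_i\Big\|>r\Big)\le2M\exp\Big(-\frac{r^2}{2\|\sum_iB_i^2\|}\Big).\tag{2.5}$$
By Talagrand's inequality [14], a convex $1$-Lipschitz function of $\varepsilon$ exceeds its median by more than $r$ with probability at most $4e^{-r^2/16}$.

*Proof.* Assume $D=1$. Write $x_i=\mathsf Va_i$ and $y_i=\mathsf Vb_i$, where $a_i$, $b_i$ and the rows $v_f$ of $\mathsf V$ lie in the unit ball of $\mathbb R^M$, and $M\le T$. From now on, $\Sigma$ and $\Delta$ denote the matrices formed from $a_i,b_i$. Those in the statement are $\mathsf V\Sigma\mathsf V^\top$ and $\mathsf V\Delta\mathsf V^\top$. Set
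$$s=64p,\qquad H=(\Sigma+sI)^{1/2},\qquad\widehat H=(\Sigma+\Delta+sI)^{1/2}.$$
We claim that, outside an event of probability at most $(T+1)e^{-3p}$,
$$\max_f|(\widehat H-H)v_f|\le C\sqrt p.\tag{2.6}$$

This implies the proposition. For signs satisfying (2.6), apply (2.2) to $\mathsf V(\widehat H-H)W$. Then apply it twice more to remove the added covariance $s\mathsf V\mathsf V^\top$. The total exceptional probability is at most $(7T+1)e^{-3p}\le e^{-p}$.

*Step 1: linearizing the square root.* For $\tau\ge1$, put
$$R_\tau=(\Sigma+\tau I)^{-1},\qquad\Delta_\tau=R_\tau^{1/2}\Delta R_\tau^{1/2}=\sum_i\varepsilon_iB_i.$$
The vectors $R_\tau^{1/2}a_i$ and $R_\tau^{1/2}b_i$ have squared norm at most $1/\tau$. Using $(X-Y)^2\preceq2X^2+2Y^2$, we get
$$\sum_iB_i^2\preceq\tau^{-1}R_\tau^{1/2}\Sigma R_\tau^{1/2}\preceq\tau^{-1}I.$$
By (2.5), $\|\Delta_\tau\|\le\sqrt{8p/\tau}$ except with probability $2Me^{-4p}$. Apply this to the at most $3n$ powers of two in $[1,n^2]$. The norm $\|\Delta_\tau\|$ is nonincreasing in $\tau$, and it is at most $n/\tau\le\tau^{-1/2}$ for $\tau\ge n^2$. So, except with probability $e^{-3p}$,
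$$\|\Delta_\tau\|\le4\sqrt{p/\tau}\le\tfrac12\qquad\text{for all }\tau\ge s.\tag{2.7}$$

The formula $\sqrt x=\pi^{-1}\int_0^\infty\big(1-u/(x+u)\big)u^{-1/2}\,du$ gives
$$\widehat H-H=\frac1\pi\int_s^\infty\sqrt{\tau-s}\;R_\tau^{1/2}\big(\Delta_\tau-\Delta_\tau^2(I+\Delta_\tau)^{-1}\big)R_\tau^{1/2}\,d\tau.$$
Denote the part that is linear in $\Delta$ by $J(\Delta)$. On the event (2.7),
$$\|\widehat H-H-J(\Delta)\|\le Cp\int_s^\infty\tau^{-3/2}\,d\tau\le C\sqrt p.\tag{2.8}$$
Work in an orthonormal eigenbasis of $H$, with eigenvalues $h_\alpha\ge1$. Evaluating the integral gives
$$J(\Delta)_{\alpha\beta}=\frac{\Delta_{\alpha\beta}}{h_\alpha+h_\beta}.$$

*Step 2: the linear term.* Fix $v=v_f$. Then
$$J(\Delta)v=\sum_i\varepsilon_iz_i,\qquad z_i=\tfrac12\big(J(a_ia_i^\top)v-J(b_ib_i^\top)v\big).$$
Let $c$ run through the $2n$ vectors $a_i,b_i$, and set $\varphi_c(h)=\langle c,(H+hI)^{-1}v\rangle$. The $\alpha$-th coordinate of $J(cc^\top)v$ is $c_\alpha\varphi_c(h_\alpha)$. Since $\sum_c\langle c,y\rangle^2\le2|Hy|^2$ for every $y$,
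$$\sum_c\varphi_c(h)^2\le2\min\{1,\|H\|^2/h^2\},\qquad\sum_c\varphi_c'(h)^2\le2/h^2.\tag{2.9}$$
For a unit vector $w$, the Cauchy–Schwarz inequality and $|c|\le1$ give
$$\sum_i\langle w,z_i\rangle^2\le\frac12\sum_c\Big(\sum_\alpha c_\alpha w_\alpha\varphi_c(h_\alpha)\Big)^2\le\frac12\sum_\alpha w_\alpha^2\sum_c\varphi_c(h_\alpha)^2\le1.$$
Thus the convex function $\varepsilon\mapsto|\sum_i\varepsilon_iz_i|$ is $1$-Lipschitz.

To bound its second moment, note that
$$|J(cc^\top)v|^2\le\sup_{h\ge1}\varphi_c(h)^2\le2\int_1^\infty|\varphi_c\varphi_c'|\,dh.$$
Sum over $c$, and use (2.9) together with $\|H\|^2\le n+s$. This gives
$$\sum_i|z_i|^2\le2\int_1^\infty\min\{1,\|H\|/h\}\,\frac{dh}h=2(1+\log\|H\|)\le Cp.$$
By Talagrand's inequality, $|J(\Delta)v|\le C\sqrt p$ except with probability $e^{-3p}$. A union bound over $f$, combined with (2.8), proves (2.6). ∎

*Proof of Theorem 1.1.* Put $L=\lceil20p\rceil$ and $q=16p$, so that $q\ge\log(8\cdot2^knT)$ for $k<L$. Set
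$$\gamma_k=2^{-k/2}\gamma_{\mathcal K}(2^kn),\qquad\Gamma=\sum_{k=0}^{L-1}\gamma_k.$$
In case (i), $\Gamma\le C_\kappa D$. In case (ii), $\Gamma\le L\gamma_{\mathcal K}(n)$ by (1.2). It therefore suffices to prove
$$\pi_{Cp\Gamma}\big(\mathcal L(S),\mathcal L(G)\big)\le e^{-p}.\tag{2.10}$$
We may assume $\Gamma>0$. Note that $\|x\|_\infty\le\Gamma$ on $\mathcal K$.

Let $\Sigma$ be the covariance of $S$. Take independent variables $X_{il}$, $i\le n$, $l\ge1$, where $X_{il}$ is a copy of $X^i$. Define
$$Y_{il}=\frac{X_{i,2l-1}-X_{i,2l}}{\sqrt2},\qquad S_k=2^{-k}\sum_i\sum_{l\le2^k}X_{il},\qquad\widehat\Sigma_k=2^{-k}\sum_i\sum_{l\le2^k}Y_{il}Y_{il}^\top.$$

*Step 1: covariances.* Let $k<L$. Swap $Y_{il}$ and $Y_{i,l+2^k}$ with probability $1/2$, independently for each $i$ and each $l\le2^k$. This preserves the joint law of the $Y_{il}$ and leaves $\widehat\Sigma_{k+1}$ unchanged.

The vectors $2^{-k/2}Y_{il}$ with $l\le2^{k+1}$ are built from $2^{k+2}n$ elements of $\mathcal K$. By (1.2), their $\gamma$-norm is at most $3\gamma_k$. Proposition 2.3, applied conditionally on these vectors, gives
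$$\mathbb E\,\pi_{Cq\gamma_k}\big(\mathcal N(\widehat\Sigma_k),\mathcal N(\widehat\Sigma_{k+1})\big)\le e^{-q}.$$

At the last level, $\mathbb E\widehat\Sigma_L=\Sigma$ and $\mathbb E\|\widehat\Sigma_L-\Sigma\|_{HS}^2\le4\cdot2^{-L}nT^2\Gamma^4$. Couple the two Gaussian laws through their square roots, and use $\|X^{1/2}-Y^{1/2}\|^2\le\|X-Y\|$ for $X,Y\succeq0$ [5]. Markov's inequality gives
$$\mathbb E\,\pi_\Gamma\big(\mathcal N(\widehat\Sigma_L),\mathcal N(\Sigma)\big)\le\Gamma^{-2}\,T\,\mathbb E\|\widehat\Sigma_L-\Sigma\|\le2T^2\sqrt n\,2^{-L/2}\le e^{-4p}.$$
Hence, by (2.1), for every $k<L$,
$$\mathbb E\,\pi_{Cq\Gamma}\big(\mathcal N(\widehat\Sigma_k),\mathcal N(\Sigma)\big)\le Le^{-q}+e^{-4p}.\tag{2.11}$$

*Step 2: sums.* Let
$$\mu_k=\mathcal L(S_k)*\mathcal N\big((1-2^{-k})\Sigma\big),$$
so that $\mu_0=\mathcal L(S)$. Choosing one member of each pair $X_{i,2l-1},X_{i,2l}$ at random shows that
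$$S_k\overset{d}{=}S_{k+1}+2^{-k-1/2}\sum_i\sum_{l\le2^k}\varepsilon_{il}Y_{il}.$$
Given all the $X_{il}$, the last term is a Rademacher sum. Its covariance is $2^{-k-1}\widehat\Sigma_k$, and its vectors have $\gamma$-norm at most $2\cdot2^{-k/2}\Gamma$.

Use Proposition 2.1 to replace its conditional law by $\mathcal N(2^{-k-1}\widehat\Sigma_k)$. Then use (2.11) to replace that by $\mathcal N(2^{-k-1}\Sigma)$. The last law is deterministic, so after these replacements $\mu_k$ becomes exactly $\mu_{k+1}$. By (2.1),
$$\pi_{Cq2^{-k/2}\Gamma}(\mu_k,\mu_{k+1})\le(L+1)e^{-q}+e^{-4p}.$$

Finally, $\mathbb E|S_L-\mathbb ES|^2=2^{-L}\operatorname{tr}\Sigma$ and $\operatorname{tr}\Sigma\le nT\Gamma^2$. Markov's inequality gives
$$\pi_\Gamma(\mu_L,\mathcal L(G))\le2^{1-L}nT\le e^{-4p}.$$
The distances add up to at most $Cp\Gamma$. The probabilities add up to at most $L(L+1)e^{-16p}+(L+1)e^{-4p}\le e^{-p}$. This proves (2.10). ∎

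## 3. Proof of Theorem 1.2

We adapt the volume argument of [17]. By [20], a nonzero matrix with $n$ columns and $\gamma_2$ norm $\gamma$ has a $k\times k$ submatrix $A$, for some $1\le k\le n$, with $|\det A|^{1/k}\ge c\gamma/\log(2n)$. So there are $x_1,\dots,x_k\in\mathcal K$ and $k$ coordinates on which they form a matrix $A$ with
$$\delta:=|\det A|^{1/k}\ge c\,\gamma_{\mathcal K}(n)/\log(2n).$$

Let $X^i$ take each of the values $\pm x_1,\dots,\pm x_k$ with probability $1/(2n)$, and the value $0$ otherwise. On the chosen coordinates, $S\in A\mathbb Z^k$ and $G=Ag$ with $g$ standard Gaussian. If $\|S-G\|_\infty\le\delta/6$, then
$$g\in\mathbb Z^k+A^{-1}[-\delta/6,\delta/6]^k.$$
The parallelepiped has volume $3^{-k}$. The standard normal density $\phi$ satisfies $\sum_{z\in\mathbb Z}\phi(x+z)\le1+\phi(0)<3/2$ for every $x$. The event therefore has probability at most $(3/2)^k3^{-k}\le1/2$. ∎

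## 4. Proofs of Theorem 1.3 and Corollary 1.6

In this section, constants may depend on $d$, on $\boldsymbol H$ and on the law of $\xi=\xi_{\boldsymbol 0}$.

*Proof of Theorem 1.3.* Fix a set $\Lambda\subset[-N,N]^d\cap\mathbb Z^d$ and a level $b>0$. Let $m_b$ and $\sigma_b^2$ be the mean and variance of $\xi\mathbf 1_{\{|\xi|\le b\}}$. Consider the independent fields
$$\boldsymbol t\mapsto\xi_{\boldsymbol j}\mathbf 1_{\{|\xi_{\boldsymbol j}|\le b\}}\mathbf 1_{\{\boldsymbol j\le\boldsymbol t\}},\qquad\boldsymbol j\in\Lambda.$$
By (1.3), Theorem 1.1(i) applies with $\kappa=0$, $D=Cb\log^dN$ and $p=C\log N$. The Gaussian field can be written as $\sum_{\boldsymbol j\in\Lambda,\,\boldsymbol j\le\boldsymbol t}(m_b+\sigma_bg_{\boldsymbol j})$, with i.i.d. standard normal $g_{\boldsymbol j}$.

A sum over a box is an alternating sum of $2^d$ sums over lower orthants. Using (2.2) as well, we obtain
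$$\max_R\Big|\sum_{\boldsymbol j\in R\cap\Lambda}(\xi_{\boldsymbol j}-g_{\boldsymbol j})\Big|\le C\Big(b\log^{d+1}N+N^d|m_b|+(1-\sigma_b)N^{d/2}\sqrt{\log N}\Big)\tag{4.1}$$
outside an event of probability at most $2/N+(2N+1)^d\,\mathbb P(|\xi|>b)$.

We have $|m_b|\le\mathbb E[|\xi|;|\xi|>b]$ and $1-\sigma_b\le2\mathbb E[\xi^2;|\xi|>b]$. In the three cases of the theorem, choose respectively
$$b=\|\xi\|_\infty,\qquad b=C'\log N\ \text{ with }C'\text{ large},\qquad b=N^{d/r}.$$
In each case, the right side of (4.1) is $O(b\log^{d+1}N)$.

Carry out this construction independently on the shells between the cubes $[-N_k,N_k]^d$. Take $N_k=2^{2^k}$ in the first two cases, and $N_k=2^k$ in the third. The exceptional probabilities are summable. In the third case this follows from $\sum_k2^{kd}\,\mathbb P(|\xi|^r>2^{kd})<\infty$.

The bounds (4.1) grow geometrically in $k$. For $N_{k-1}<N\le N_k$, the $k$-th bound has the order claimed at $N$. Summing over the first $k$ shells and applying the Borel–Cantelli lemma completes the proof. ∎

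*Proof of Corollary 1.6.* For (i), apply (1.4) in $\ell^2(\Lambda)$. The fields $X^i$ and the indicators of the orthants all have norm at most $|\Lambda|^{1/2}$.

For (ii), first consider one coordinate, with $\delta=H-1/2$. For $1\le t\le N$, put
$$\beta_t(s)=\sum_{j=1}^t\psi_\delta(j-s),\qquad c_t(u)=\beta_t(u+1)-\beta_t(u)=\psi_\delta(-u)-\psi_\delta(t-u).$$
The function $\beta_t$ vanishes for $s>t$ and tends to zero at $-\infty$. Hence
$$\beta_t=\sum_{u<t}c_t(u)\mathbf 1_{(u,t]}.$$
For $j\ge0$, we have $|\psi_\delta(j)|\le C(1+j)^{\delta-1}$ and $|\psi_\delta(j+1)-\psi_\delta(j)|\le C(1+j)^{\delta-2}$. When $\delta=0$, the sequence $\psi_\delta$ is supported at $0$. Splitting the sum at $u=-N$ gives, for $N\ge2$,
$$\sum_{u<t}|c_t(u)|\Big(\frac{\log(N+|u|)}{\log N}\Big)^{d+1}\le CN^{\delta_+}.\tag{4.2}$$

The difference in (ii) is the almost sure limit, as $M\to\infty$, of
$$\sum_{\boldsymbol s\in[-M,M]^d}\ \prod_{k=1}^d\beta^{(k)}_{t_k}(s_k)\,(\xi_{\boldsymbol s}-g_{\boldsymbol s}),$$
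where $\beta^{(k)}$ corresponds to $H_k$. Expand each factor into indicators as above. By Theorem 1.3, the sum of $\xi-g$ over $[-M,M]^d\cap\prod_k(u_k,t_k]$ has modulus at most $\Xi\log^{d+1}(N+\max_k|u_k|)$, for a single almost surely finite $\Xi$. Applying (4.2) in each coordinate gives the required bound, uniformly in $M$ and $\boldsymbol t$. ∎

## 5. Proofs of Theorems 1.4 and 1.5

*Proof of Theorem 1.4.* A sample from $F$ can be written as $(F_k^{-1}(U_k))_{k\le d}$, where the $F_k$ are the marginals of $F$ and $\boldsymbol U$ has uniform marginals. Since $F_k^{-1}(u)\le x$ exactly when $u\le F_k(x)$, we may assume that $F$ has uniform marginals.

(i) On the grid of points $\boldsymbol t/n$, $\boldsymbol t\in\{1,\dots,n\}^d$, the summands of $nF_n$ are $\mathbf 1_{\{\lceil n\boldsymbol U_i\rceil\le\boldsymbol t\}}$. Theorem 1.1(i) and (1.3), with $p=C_{d,A}\log n$, give the required bound on the grid.

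It remains to bound the oscillations within grid cells. Two orthants with corners in the same cell differ within $d$ slabs, each of probability $1/n$. By Chernoff's bound, each of the $dn$ slabs contains at most $C_{d,A}\log n$ sample points, except with probability $n^{-A}/3$.

The field $\sqrt nB$ satisfies $\mathbb E|\sqrt nB(\boldsymbol x)-\sqrt nB(\boldsymbol y)|^2\le n\|\boldsymbol x-\boldsymbol y\|_1$. By Dudley's bound, its expected oscillation on a cell is at most $C_d$. By Gaussian concentration, all these oscillations are at most $C_{d,A}\sqrt{\log n}$, except with probability $n^{-A}/3$. This proves (i).

(ii) Treat time as one more coordinate, using the summands $\mathbf 1_{\{\lceil n\boldsymbol U_i\rceil\le\boldsymbol t\}}\mathbf 1_{\{i\le k\}}$. The argument for (i) gives a coupling with error at most $C_d\log^{d+2}n$ for all $k\le n$ at once, except with probability $1/n$. Use such couplings independently on consecutive blocks of lengths $2^{2^j}$. The errors grow geometrically in $j$, and the Borel–Cantelli lemma gives (ii).

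(iii) We use the small ball estimate for the Brownian sheet $\mathbb W$ on $[0,1]^d$. It is due to Talagrand [27] for $d=2$ and to Bilyk, Neumayer and Ullrich [6] for all $d\ge2$. It states that, for small $\eta$,
$$\mathbb P(\|\mathbb W\|_\infty\le\eta)\le\exp\big(-c_0\eta^{-2}\log^{2d-1}(1/\eta)\big),$$
with $c_0=c_0(d)>0$. Write $\mathbb W(\boldsymbol x)=B(\boldsymbol x)+x_1\cdots x_d\,\mathbb W(\boldsymbol 1)$, where the two terms are independent. Then
$$\mathbb P(\|B\|_\infty\le\eta)\le C\eta^{-1}\,\mathbb P(\|\mathbb W\|_\infty\le2\eta).\tag{5.1}$$

Round the sample points up to the grid of mesh $n^{-3}$. Except with probability $d/n$, no slab of this grid contains two points. In that case, rounding changes $nF_n$ by at most $d$. There are at most $n^{3dn}$ rounded samples.

So, outside that event, a coupling error of at most $r$ forces $\sqrt nB$ to lie within $r+d$ of one of $n^{3dn}$ fixed functions. By Anderson's inequality, each such ball has probability at most that of the centered ball. Take $r=c\log^{d-1}n$, and apply (5.1) with $\eta=(r+d)/\sqrt n$. For large $n$, the probability in (iii) is at most
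$$\frac dn+n^{3dn+1}\exp\big(-c_1c^{-2}\,n\log n\big),$$
where $c_1>0$ depends only on $d$. This tends to zero if $c$ is small enough. ∎

*Proof of Theorem 1.5.* Constants may depend on $V$, $K_0$ and $A$. Choose an $n^{-1/2}$-net $\mathcal F_0$ of $\mathcal F$ in $L^2(P)$, of size $T\le K_0n^V$.

The differences between the functions in $\mathcal F$ and their nearest net points form a uniformly bounded class. It has polynomial uniform covering numbers, and variances at most $\sigma^2=1/n$. For such a class, the supremum of the unnormalized empirical process has mean at most
$$C\big(\sigma\sqrt{n\log(2/\sigma)}+\log(2/\sigma)\big).$$
It exceeds twice its mean by more than $C(\sigma\sqrt{nx}+x)$ with probability at most $e^{-x}$ [11, Chapter 3]. It is therefore at most $C\log n$, except with probability $n^{-A}/3$. Dudley's bound and Gaussian concentration give the same conclusion for $\sqrt n\,G_P$. So it suffices to construct the coupling on $\mathcal F_0$.

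Let $\mathcal K$ be the set of vectors $(f(x))_{f\in\mathcal F_0}$, as $x$ ranges over the sample space. Fix points $x_1,\dots,x_m$. By the dual formula for $\gamma_2$ [16], the $\gamma_2$ norm of the matrix $(f(x_i))$ is the maximum of the trace norm of
$$\big(\sqrt{w_f}\,f(x_i)\sqrt{\nu_i}\,\big)_{f,i}$$
over probability vectors $w$ and $\nu$.

Let $s_1\ge s_2\ge\cdots$ be the singular values of this matrix. They are at most $1$, and at most $m$ of them are nonzero. For $j\ge K_0$, condition (1.5) with $Q=\sum_i\nu_i\delta_{x_i}$ provides a net of at most $j$ functions with radius $(K_0/j)^{1/(2V)}$. Replacing each $f$ by its nearest net point gives a matrix of rank at most $j$ within that Hilbert–Schmidt distance. Hence
$$\sum_{j<l\le2j}s_l\le\sqrt j\,\Big(\sum_{l>j}s_l^2\Big)^{1/2}\le Cj^{1/2-1/(2V)}.$$
Since $V>1$, summing over dyadic $j\le m$ gives $\gamma_{\mathcal K}(m)\le Cm^{1/2-1/(2V)}$. Theorem 1.1(i), with $\kappa=1/2-1/(2V)$ and $p=C\log n$, completes the proof. ∎

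## References

1. R. Alexander. Geometric methods in the study of irregularities of distribution. *Combinatorica* 10 (1990).
2. W. Banaszczyk. Balancing vectors and Gaussian measures of $n$-dimensional convex bodies. *Random Structures Algorithms* 12 (1998).
3. J. Beck. Lower bounds on the approximation of the multivariate empirical process. *Z. Wahrsch. Verw. Gebiete* 70 (1985).
4. P. Berthet and D. M. Mason. Revisiting two strong approximation results of Dudley and Philipp. *IMS Lecture Notes Monogr. Ser.* 51 (2006).
5. R. Bhatia. *Matrix Analysis*. Springer, 1997.
6. D. Bilyk, S. Neumayer and T. Ullrich. The small ball problem for the Brownian sheet: sharp bounds via entropy numbers in $L_\infty$. arXiv:2611.09495 (2026).
7. T. Bonis. Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. *Probab. Theory Related Fields* 178 (2020).
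8. M. D. Cattaneo and R. R. Yu. Strong approximations for empirical processes indexed by Lipschitz functions. *Ann. Statist.* 53 (2025).
9. M. Csörgő and P. Révész. A new method to prove Strassen type laws of invariance principle II. *Z. Wahrsch. Verw. Gebiete* 31 (1975).
10. R. Eldan, D. Mikulincer and A. Zhai. The CLT in high dimensions: quantitative bounds via martingale embedding. *Ann. Probab.* 48 (2020).
11. E. Giné and R. Nickl. *Mathematical Foundations of Infinite-Dimensional Statistical Models*. Cambridge University Press, 2016.
12. D. Haussler. Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik–Chervonenkis dimension. *J. Combin. Theory Ser. A* 69 (1995).
13. J. Komlós, P. Major and G. Tusnády. An approximation of partial sums of independent RV's, and the sample DF, I and II. *Z. Wahrsch. Verw. Gebiete* 32 (1975) and 34 (1976).
14. M. Ledoux. *The Concentration of Measure Phenomenon*. American Mathematical Society, 2001.
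15. M. Ledoux, I. Nourdin and G. Peccati. Stein's method, logarithmic Sobolev and transport inequalities. *Geom. Funct. Anal.* 25 (2015).
16. T. Lee, A. Shraibman and R. Špalek. A direct product theorem for discrepancy. *Proc. 23rd IEEE Conference on Computational Complexity* (2008).
17. L. Lovász, J. Spencer and K. Vesztergombi. Discrepancy of set-systems and matrices. *European J. Combin.* 7 (1986).
18. P. Massart. Strong approximation for multivariate empirical and related processes, via KMT constructions. *Ann. Probab.* 17 (1989).
19. J. Matoušek. *Geometric Discrepancy*. Springer, 1999.
20. J. Matoušek, A. Nikolov and K. Talwar. Factorization norms and hereditary discrepancy. *Int. Math. Res. Not.* (2020).
21. F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. *J. Funct. Anal.* 173 (2000).
22. E. Rio. Strong approximation for set-indexed partial sum processes via KMT constructions I. *Ann. Probab.* 21 (1993).
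23. E. Rio. Local invariance principles and their application to density estimation. *Probab. Theory Related Fields* 98 (1994).
24. E. Rio. Vitesses de convergence dans le principe d'invariance faible pour la fonction de répartition empirique multivariée. *C. R. Acad. Sci. Paris Sér. I* 322 (1996).
25. Y. Shen and Y. Wang. Operator-scaling Gaussian random fields via aggregation. *Bernoulli* 26 (2020). arXiv:1712.08058.
26. V. Strassen. The existence of probability measures with given marginals. *Ann. Math. Statist.* 36 (1965).
27. M. Talagrand. The small ball problem for the Brownian sheet. *Ann. Probab.* 22 (1994).
28. J. A. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12 (2012).
29. G. Tusnády. A remark on the approximation of the sample df in the multidimensional case. *Period. Math. Hungar.* 8 (1977).
30. A. Yu. Zaitsev. Multidimensional version of the results of Komlós, Major and Tusnády for vectors with finite exponential moments. *ESAIM Probab. Statist.* 2 (1998).
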